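\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Lt}{{\rm L}^2}
\newcommand{\Rel}{{\rm Rel}}

\begin{document}
\title{Riesz bases from generic wavelets:\\ critical sampling over general dilation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Coorbit theory turns every well-localized wavelet into a frame, provided that its continuous wavelet transform is sampled finely enough. We show that for a generic wavelet the redundancy can be removed completely. For an open and dense set of Schwartz functions with vanishing moments, every sufficiently fine set of translations and scalar dilations contains a subset that generates a Riesz basis of $\Lt(\R^d)$, and an unconditional basis for a prescribed range of homogeneous Besov spaces. One generator suffices in every dimension, and there are smooth, compactly supported generators. A generic wavelet generates bases on sets of arbitrarily small and of arbitrarily large density. In particular, it has no Nyquist rate.

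The results are proved for all irreducibly admissible dilation groups, in the form of an alternative: if a group admits well-localized bases at all, then a generic wavelet generates such bases by sampling. This applies to similitude groups, diagonal groups, and their products with arbitrary admissible groups. The corresponding statements for frames and for Riesz sequences hold for every admissible group, including the shearlet groups.
\end{abstract}

\noindent{\small {\bf Keywords:} continuous wavelet transform; coorbit spaces; Riesz bases; irregular wavelet frames; affine density; molecules; shearlets}

\noindent{\small {\bf AMS Subject Classification:} 42C15; 42C40; 46E35}

\section{Introduction}

There are two ways of arriving at a discrete wavelet system. One can fix a grid and construct a function that fits it. This is how the orthonormal bases of Meyer and Daubechies are obtained \cite{Me,Da2}, and the functions in question are very special. Or one can fix the function and sample its continuous wavelet transform. The coorbit theory of Feichtinger and Gr\"ochenig \cite{FG,Gr} shows that the second approach succeeds whenever the function is well localized and the sampling is fine enough. For wavelets with dilations from a general matrix group, F\"uhr \cite{Fu} reduced the localization hypothesis to smoothness, decay and vanishing moments; see also \cite{Fu2,FR}. The second approach is far more flexible than the first. But it produces redundant frames rather than bases, and it does not tell us how many samples are really needed.

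At the other extreme, very sparse sampling produces incomplete Riesz sequences. Both regimes come with well-localized dual systems \cite{RVV,VV}. This paper is about what happens in between. Can a given wavelet be sampled {\em critically}, so that the resulting system is both a frame and a Riesz sequence? Is there a critical density that separates the two regimes?

In the best understood situations, there is a critical density and there is no basis. This is the case for Gabor systems with well-localized windows on arbitrary point sets \cite{GOR}, for their analogs over nilpotent groups \cite{EV}, and, by Seip's theorem \cite{Se}, for the Cauchy wavelets. For recent work on approaching the critical density, see \cite{BV}. We will show that the typical wavelet behaves in the opposite way on both counts.

\subsection{Critical sampling of isotropic wavelets}

We first state the result for scalar dilations. Let $\cS_0(\R^d)$ be the space of Schwartz functions all of whose moments vanish, with the Schwartz topology. Upper and lower densities are defined in Definition \ref{def:dens}; for the grid $\{(a^jbz,a^j):j\in\Z,z\in\Z^d\}$ both equal $1/(b^d\log a)$.

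\begin{theorem}\label{thm:intro}
Let $d\ge1$ and $s_0,\varepsilon>0$. There is an open and dense subset of $\cS_0(\R^d)$ whose elements $\psi$ have the following properties.
\begin{enumerate}
\item[(a)] There is a separated set $\Gamma\subset\R^d\times\R^+$ such that the functions
\[
t^{-d/2}\,\psi\Big(\frac{\cdot-x}{t}\Big)~,\qquad (x,t)\in\Gamma~,
\]
form a Riesz basis of $\Lt(\R^d)$, and an unconditional basis of $\dot B^s_{p,q}(\R^d)$ for all $|s|\le s_0$ and $1\le p,q<\infty$.
\item[(b)] The set $\Gamma$ can be chosen with upper density less than $\varepsilon$. It can also be chosen with lower density greater than $1/\varepsilon$.
\item[(c)] Every sufficiently fine sampling set in $\R^d\times\R^+$ contains a set $\Gamma$ as in (a).
\end{enumerate}
There are also functions $\psi\in C_c^\infty(\R^d)$ with these properties.
\end{theorem}

By Baire's theorem, a generic $\psi$ has these properties for all $s_0$ and $\varepsilon$, with $\Gamma$ depending on the parameters. The proof is given in Subsection \ref{sub:sim}.

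To our knowledge the theorem is new even for $d=1$. Part (c) says that the frames provided by \cite[Theorem 2.7]{Fu} generically contain bases. Part (b) concerns the question of a Nyquist rate for wavelets, discussed in \cite[Section 4.1]{Da2}. Since one can dilate $\psi$, such a rate would have to depend on the wavelet. Daubechies \cite{Da1} observed that the Meyer wavelet continues to generate a Riesz basis when the translation step varies in a small interval, and Balan \cite{Ba} quantified this. Heil and Kutyniok \cite{HK1,HK2} showed that frames of well-localized wavelets have finite upper and positive lower affine density. By part (b), these conditions cannot be made quantitative for a generic wavelet, even with constants depending on that wavelet.

The mechanism is as follows. Samples at several nearby scales give access to finite differences of $\psi$ in the scale variable. A small dilation hardly moves a function that is concentrated near the origin, but it moves a bump at distance $r$ by an amount proportional to $r$. A perturbation of size $r^{1/2-k}$ at distance $r$ is therefore negligible in differences of order less than $k$, and it dominates the difference of order $k$. In this way finitely many functions can be hidden in the tail of a given wavelet, and each of them can be retrieved by one additional sample. It remains to find a basis that contains the differences of lower order, and whose other elements can be retrieved in this manner. Here we use that the affine group is not unimodular.

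Genericity cannot be replaced by smoothness, decay and moment conditions of finite order; see Remark \ref{rem:seip}. The sampling sets that we construct consist of tight clusters, and we obtain no useful estimate of the Riesz bounds. Nor does the method decide the question for a specific wavelet given in advance.

\subsection{Overview of the paper}

Section \ref{sec:loc} introduces the wavelet spaces associated to a general dilation group, together with a calculus of almost diagonal operators. This material is a variant of known techniques \cite{FJ,GP,RVV}. Section \ref{sec:main} contains the main result, Theorem \ref{thm:main}. For frames and Riesz sequences it has no hypothesis beyond admissibility. For bases it requires that the group has some well-localized basis, whose elements need not be related to each other by the group action. A condition of this type is clearly necessary. In Section \ref{sec:ex} we verify it for several classes of groups.

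\section{Localized systems over general dilation groups}\label{sec:loc}

We use the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi i\langle x,\xi\rangle}dx$, and call ${\rm supp}\,\widehat f$ the spectrum of $f$. The derivative in direction $v$ is $\partial_v$, and $\|h\|$ is the operator norm of a matrix. We abbreviate $\Lt=\Lt(\R^d)$.

Let $H<{\rm GL}(d,\R)$ be closed, with Lie algebra $\mathfrak h$. Let $G=\R^d\rtimes H$, with product $(x,h)(y,h')=(x+hy,hh')$ and left Haar measure $d\mu=|\det h|^{-1}dx\,dh$. Put
\[
\pi(x,h)f=|\det h|^{-1/2}f(h^{-1}(\cdot-x))~,\qquad \cW_\theta f(g)=\langle f,\pi(g)\theta\rangle~.
\]
We identify $h$ with $(0,h)$, and write $T_y$ both for $(y,{\rm id})$ and for the operator $\pi(y,{\rm id})$.

Throughout, $H$ is {\bf irreducibly admissible}: the dual action $\xi\mapsto h^T\xi$ has an open orbit $\cO$ of full measure, with compact stabilizers. The action on $\cO$ is then proper, $\cO$ is invariant under nonzero scalars, and
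\[
\|\cW_\theta f\|_2^2=c_\theta\|f\|_2^2~,\qquad c_\theta=\int_H|\widehat\theta(h^T\xi)|^2dh\quad(\xi\in\cO)~;
\]
see \cite{Fu2}. Let $\cE=\mathcal F^{-1}C_c^\infty(\cO)$, and fix $\varphi\in\cE$ with $c_\varphi=1$.

The group $G$ is not unimodular. Indeed, the function $\varphi'$ with Fourier transform $\widehat\varphi(2\,\cdot)$ also has $c_{\varphi'}=1$. Unimodularity would give $\|\varphi'\|_2=\|\cW_\varphi\varphi'\|_2=\|\cW_{\varphi'}\varphi\|_2=\|\varphi\|_2$, which is false.

The function $\omega(x,h)=\max(1,|x|+\|h\|)$ is submultiplicative. Hence
\[
\rho(g)=\max(\omega(g),\omega(g^{-1}))
\]
is a symmetric, submultiplicative weight with compact sublevel sets. Let $Q=\{\rho\le2\}$. For $N\in\N$ define
\[
|f|_N=\sup_{g\in G}\rho(g)^N|\cW_\varphi f(g)|~,\qquad \cS_N=\{f\in\Lt:|f|_N<\infty\}~,\qquad \cS_H=\bigcap_N\cS_N~.
\]
We give $\cS_H$ the topology defined by all the norms $|\cdot|_N$.

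A family $\Lambda=(\lambda_i)_{i\in I}$ in $G$, possibly with repetitions, is {\bf relatively separated} if $\Rel(\Lambda)=\sup_g\#\{i:\lambda_i\in gQ\}$ is finite. It is {\bf separated} if the elements $\lambda_i^{-1}\lambda_j$ with $i\ne j$ avoid a neighborhood of the identity, and {\bf $U$-dense} if $\bigcup_i\lambda_iU=G$. A {\bf net} is a relatively separated family that is $U$-dense for some compact $U$. We use the same terms in $H$.

\begin{lemma}\label{lem:basic}
There is $N_0\in\N$ such that the following hold, with constants $C$ independent of $g$, $\Lambda$ and the functions.
\begin{enumerate}
\item[(a)] $\rho^{-N_0}\in{\rm L}^1(G)$, and $\sum_i\rho(g^{-1}\lambda_i)^{-N_0}\le C\,\Rel(\Lambda)$. The spaces $\cS_N$ with $N\ge N_0$ are complete, and $\cS_H$ is a Fr\'echet space.
\item[(b)] $|\pi(g)f|_N\le\rho(g)^N|f|_N$ and $|\langle f_1,\pi(g)f_2\rangle|\le C|f_1|_{N+N_0}|f_2|_{N+N_0}\,\rho(g)^{-N}$. For $f\in\cS_{N+1}$, the map $g\mapsto\pi(g)f$ is continuous into $\cS_N$.
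\item[(c)] If $f\in\cE$ has spectrum in a fixed compact set $K\subset\cO$, then $|f|_N\le C_{K,N}\|\widehat f\|_{C^N}$.
\item[(d)] Let $N\ge N_0$ and $0\ne\theta\in\cS_{N+2N_0}$. Every bounded subset of $\cS_{N+2N_0}$ can be approximated uniformly in $|\cdot|_N$, to any accuracy, by a finite subset of ${\rm span}\,\pi(G)\theta$. In particular, $\cE$ is dense in $\cS_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Regard $G$ as a closed subgroup of ${\rm GL}(d+1,\R)$, so that $\|g^{\pm1}\|\le C\rho(g)$. Let $V=\{u\in G:\|u^{\pm1}-{\rm id}\|<1/2\}$. If $\rho(g),\rho(g')\le t$ and $g^{-1}g'\notin V$, then $\|g-g'\|\ge c/t$. Hence $\{\rho\le t\}$ is covered by $Ct^{2(d+1)^2}$ left translates of $V$, and we can take $N_0=2(d+1)^2+1$. For the sum, compare each term with the mean of $\rho(g^{-1}\cdot)^{-N_0}$ over $\lambda_iQ$. Completeness follows from $\|f\|_2\le C|f|_{N_0}$.

(b) We have $\cW_\varphi\pi(g)f=\cW_\varphi f(g^{-1}\cdot)$. The two estimates follow from submultiplicativity, part (a) and the isometry property of $\cW_\varphi$. For continuity at the identity, use the additional factor $\rho^{-1}$ outside a large compact subset of $G$, and strong continuity of $\pi$ inside it.

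(c) We have $\cW_\varphi f(x,h)=|\det h|^{1/2}\int\widehat f(\xi)\overline{\widehat\varphi(h^T\xi)}e^{2\pi i\langle x,\xi\rangle}d\xi$. By properness, this vanishes unless $h$ lies in a compact set. Now integrate by parts.

(d) By (b), $|\cW_\theta f|\le C\rho^{-N-N_0}$ uniformly for $f$ in a bounded subset of $\cS_{N+2N_0}$. In particular $0<c_\theta<\infty$, and the integral
\[
f=c_\theta^{-1}\int_G\cW_\theta f(g)\,\pi(g)\theta\,d\mu(g)
\]
converges in $\cS_N$, with uniformly small tails. On a large compact set, replace $g\mapsto\pi(g)\theta$ by a step function. This gives uniform approximations $\sum_jc_j\pi(g_j)\theta$ with finitely many fixed points $g_j$ and bounded coefficients. Round the coefficients to a finite set.
\end{proof}

We now turn to operators. A {\bf model space} is one of the following Hilbert spaces, each equipped with a Parseval system $(e_t)$ whose indices $t$ have locations $\lambda_t\in G$:
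\begin{itemize}
\item $\Lt$, with $e_g=\pi(g)\varphi$, $\lambda_g=g$ and the measure $\mu$;
\item $\ell^2(I)$, with its standard basis, counting measure, and a relatively separated family $(\lambda_i)_{i\in I}$;
\item a finite direct sum of such spaces.
\end{itemize}
For $r\ge1$ let $\rho_r(x,h)=\rho(x/r,h)$. This is again a symmetric, submultiplicative weight, and
\begin{equation}\label{eq:rho}
\rho_r\le\rho\le r\rho_r~,\qquad \rho_r(T_y)\le2\quad\mbox{for }|y|\le r~.
\end{equation}
For a bounded operator $A$ between model spaces, put $\alpha(s,t)=|\langle Ae_t,e_s\rangle|\,\rho_r(\lambda_s^{-1}\lambda_t)^N$ and
\[
\|A\|_{N,r}=\max\Big(\sup_s\int\alpha(s,t)\,dt~,~\sup_t\int\alpha(s,t)\,ds\Big)~.
\]
We call $A$ {\bf $N$-local} if this is finite. By (\ref{eq:rho}), the notion does not depend on $r$. The norm $\|\cdot\|_{N,r}$ dominates the operator norm by Schur's test. It is complete, submultiplicative and invariant under taking adjoints. By Lemma \ref{lem:basic}, the identity on $\Lt$ is $N$-local for all $N$, and locality does not depend on the choice of $\varphi$. An {\bf $N$-local isomorphism} is an $N$-local operator with $N$-local inverse.

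Let $S:\ell^2(I)\to\Lt$ be the synthesis operator of a family $f_i=\pi(\lambda_i)\eta_i$. The definition and Lemma \ref{lem:basic}(a) give
\begin{equation}\label{eq:synth}
\sup_i|\eta_i|_N\le\|S\|_{N,1}\le C\,\Rel(\Lambda)\sup_i|\eta_i|_{N+N_0}~.
\end{equation}

\begin{definition}
Let $(f_i)_{i\in I}$ be a family located on a net, with $N$-local synthesis operator $S$. It is an {\bf $N$-localized frame, Riesz sequence} or {\bf basis} if $S$ has an $N$-local right, left or two-sided inverse, respectively. We refer to these as the three {\bf kinds} of localized systems.
\end{definition}

By (\ref{eq:synth}), localized bases are, up to a fixed loss in $N$, the Riesz bases that consist of molecules and have biorthogonal molecules in the sense of \cite{GP,RVV}. The kind of a system is preserved when $S$ is composed, on either side, with an $N$-local isomorphism. It is also preserved when the locations are moved by a {\bf bounded displacement}, that is, when $\lambda_i$ is replaced by $\lambda_i'$ with $\sup_i\rho(\lambda_i^{-1}\lambda_i')<\infty$.

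\begin{lemma}\label{lem:stab}
For every $N$-localized system with synthesis operator $S$, there is $\kappa>0$ with the following property. If $\|S'-S\|_{N,r}<\kappa$ for some $r\ge1$, then $S'$ is the synthesis operator of an $N$-localized system of the same kind. In particular, the kind is preserved by changes of the $\eta_i$ that are uniformly small in $|\cdot|_{N+N_0}$.
\end{lemma}

\begin{proof}
Let $A$ be the $N$-local inverse, and put $\kappa=1/\|A\|_{N,1}$. Since $\|A\|_{N,r}\le\|A\|_{N,1}$, the operators $1+A(S'-S)$ and $1+(S'-S)A$ are inverted by Neumann series in $\|\cdot\|_{N,r}$. The last statement follows from (\ref{eq:synth}).
\end{proof}

\begin{remark}\label{rem:frame}\rm
Localized frames of every order exist, by the usual band-limited construction. Choose a net $\Lambda_H\subset H$ and a real $\chi\in C_c^\infty(\cO)$ such that $\sigma(\xi)=\sum_{h\in\Lambda_H}\chi(h^T\xi)^2$ is bounded below on $\cO$. Define $\widehat{\varphi_h}=\chi\cdot\sigma(h^{-T}\cdot)^{-1/2}$. By properness and Lemma \ref{lem:basic}(c), the $\varphi_h$ are bounded in each $\cS_N$. For small $\delta>0$, Fourier series on a cube containing ${\rm supp}\,\chi$ show that the functions $\delta^{d/2}\pi(hT_z)\varphi_h$, with $h\in\Lambda_H$ and $z\in\delta\Z^d$, form a Parseval frame. Thus $SS^*=1$.
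\end{remark}

\begin{remark}\label{rem:coorbit}\rm
Let $Y={\rm L}^{p,q}_v(G)$, with $1\le p,q<\infty$, have a control weight $v_0\le C\rho^s$; see \cite[Section 2]{Fu} for these notions. If $N\ge s+N_0$, then $\rho^{-N}$ lies in the two-sided Wiener amalgam space of ${\rm L}^1_{v_0}$. For a family with $|\cW_\varphi f_i(g)|\le C\rho(\lambda_i^{-1}g)^{-N}$, the coefficient map $Co(Y)\to Y_d$ and the synthesis map $Y_d\to Co(Y)$ are then bounded \cite{GP,VV}. This applies to an $N$-localized basis and to its dual. Finite sequences are dense in $Y_d$, and $\cE$ is dense in $Co(Y)$. Hence an $N$-localized basis is an unconditional basis of $Co(Y)$, with coefficient space $Y_d$.
\end{remark}

\begin{definition}\label{def:dens}
For $R>0$ and a compact set $C\subset H$ with nonempty interior, let $B(C,R)=\{(hx,h):h\in C,\ |x|\le R\}$. The upper and lower densities of $\Gamma\subset G$ are
\begin{align*}
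D^+(\Gamma)&=\inf_C\,\limsup_{R\to\infty}\,\sup_{g\in G}\frac{\#(\Gamma\cap gB(C,R))}{\mu(B(C,R))}~,\\
D^-(\Gamma)&=\sup_C\,\liminf_{R\to\infty}\,\inf_{g\in G}\frac{\#(\Gamma\cap gB(C,R))}{\mu(B(C,R))}~.
\end{align*}
\end{definition}

For the $ax+b$ group, these are the boxes used in \cite{HK1}.

\section{Statement and proof of the main result}\label{sec:main}

We write $\pi(\Gamma)\psi$ for the family $(\pi(\gamma)\psi)_{\gamma\in\Gamma}$, located on $\Gamma$.

\begin{theorem}\label{thm:main}
Let $H$ be irreducibly admissible, $N\in\N$ and $\varepsilon>0$. Fix one of the kinds frame, Riesz sequence or basis. In the case of bases, assume that some $(N+3N_0)$-localized basis exists. Then there is an open and dense subset of $\cS_H$ whose elements $\psi$ have the following properties.
\begin{enumerate}
\item[(a)] There are separated nets $\Gamma,\Gamma'\subset G$ with $D^+(\Gamma)<\varepsilon$ and $D^-(\Gamma')>1/\varepsilon$, such that $\pi(\Gamma)\psi$ and $\pi(\Gamma')\psi$ are $N$-localized systems of the given kind.
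\item[(b)] There is a neighborhood $U$ of the identity such that every $U$-dense subset of $G$ contains a separated net $\Gamma''$ for which $\pi(\Gamma'')\psi$ is an $N$-localized system of the given kind.
\end{enumerate}
If $\cS_{N+3N_0}$ contains a nonzero element of $C_c^\infty(\R^d)$, then there are also functions $\psi\in C_c^\infty(\R^d)$ satisfying (a) and (b).
\end{theorem}

Baire's theorem turns this into an alternative.

\begin{corollary}
For each irreducibly admissible $H$, exactly one of the following holds.
\begin{enumerate}
\item[(i)] For some $N$, there is no $N$-localized basis at all.
\item[(ii)] For every $\psi$ in a dense $G_\delta$ subset of $\cS_H$ and every $N$, each sufficiently fine sampling of $\pi(G)\psi$ contains an $N$-localized basis.
\end{enumerate}
\end{corollary}

The proof of the theorem needs five lemmas. The first is the standard matching argument for nonamenable metric spaces \cite{DSS,Wh}, with the modular function supplying the expansion.

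\begin{lemma}\label{lem:match}
For any two nets $(\lambda_i)_{i\in I}$ and $(\lambda_j')_{j\in J}$ in $G$, there is a bijection $I\to J$ of bounded displacement.
\end{lemma}

\begin{proof}
Let $G=\bigcup_j\lambda_j'K$ with $K$ compact. For a finite set $F\subset I$, the set $E=\bigcup_{i\in F}\lambda_iQ$ has measure at least $\#F\,\mu(Q)/\Rel(\Lambda)$. Since $G$ is not unimodular, there is $b\in G$, independent of $F$, with $\mu(Eb)\ge\#F\,\mu(K)$. The set $Eb$ is covered by those $\lambda_j'K$ for which $\lambda_j'\in EbK^{-1}$, so there are at least $\#F$ such indices $j$. Hall's theorem for locally finite graphs gives an injection $i\mapsto j(i)$ with $\lambda'_{j(i)}\in\lambda_iQbK^{-1}$. By symmetry there is also an injection $J\to I$ of bounded displacement. The Schr\"oder--Bernstein construction combines them into the required bijection.
\end{proof}

For a net $\Lambda_H\subset H$ and $L\ge1$, consider the grid
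\[
\Gamma_0=\{hT_z=(hz,h)~:~h\in\Lambda_H,\ z\in L\Z^d\}~.
\]
It is a net in $G$. Right multiplication by $T_y$ translates each level $h$ as a whole. Hence
\begin{equation}\label{eq:grid}
\sup_{y\in\R^d}\Rel(\Gamma_0T_y)<\infty~,\qquad\Gamma_0T_y=\Gamma_0\quad\mbox{for }y\in L\Z^d~.
\end{equation}
We say that a statement holds for {\bf sparse} $\Lambda_H$ if there is a compact set $C_0\subset H$ such that it holds whenever $h^{-1}h'\notin C_0$ for all distinct $h,h'\in\Lambda_H$. Such nets always exist: take a maximal set with this property.

The second lemma makes room for a prescribed Riesz sequence. The argument is modelled on Pe{\l}czy\'nski's decomposition method \cite{Pe}.

\begin{lemma}\label{lem:absorb}
Let $a_1,\ldots,a_m\in\cE$ be linearly independent, and $N\in\N$. For sparse $\Lambda_H$ and all sufficiently large $L$, there is an $N$-local isomorphism
\[
J:\ell^2(\Gamma_0\times\{1,\ldots,m\})\oplus\Lt\to\Lt\qquad\mbox{with}\qquad J(e_{\gamma,l},0)=\pi(\gamma)a_l~.
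\]
In particular, the functions $\pi(\gamma)a_l$ form an $N$-localized Riesz sequence.
\end{lemma}

\begin{proof}
Add a further independent function $a_{m+1}\in\cE$. Let $A$ be the synthesis operator of the functions $\pi(\gamma)a_l$, indexed by $I=\Gamma_0\times\{1,\ldots,m+1\}$. For sparse $\Lambda_H$, properness implies that functions on different levels $h$ have disjoint spectra. Within a level, the entries of $A^*A$ are of the form $\langle T_za_{l'},a_l\rangle$ with $z\in L\Z^d$. The entries with $z=0$ form a block diagonal matrix, whose blocks equal the invertible Gram matrix of the $a_l$. The remaining part tends to zero in $\|\cdot\|_{N,1}$ as $L\to\infty$. So for large $L$, the operator $B=(A^*A)^{-1}A^*$ is $N$-local, and $BA=1$.

Let $\iota$ be the inclusion of $\ell^2(\Gamma_0\times\{1,\ldots,m\})$ into $\ell^2(I)$. Lemma \ref{lem:match} gives a bijection $I\to\Gamma_0\times\{m+1\}$ of bounded displacement. It induces an $N$-local isometry $V$ of $\ell^2(I)$, with $\iota^*V=0$ and $\iota\iota^*+VV^*=1$. Define
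\[
J(c,f)=A\iota c+AVBf+(1-AB)f~.
\]
Using $B(1-AB)=0$ and $(1-AB)A=0$, one checks that
\[
J^{-1}f=\big(\iota^*Bf~,~AV^*Bf+(1-AB)f\big)~.
\]
Both operators are $N$-local.
\end{proof}

We next choose the direction in which differences will be taken. Since $\cO$ is open, the map $\mathfrak h\ni X\mapsto X^T\xi_0\in\R^d$ is onto for $\xi_0\in\cO$. Solving $X^T\xi_0=\xi_0$ and rescaling, we find $X\in\mathfrak h$ with a nonzero real eigenvalue and $\|X\|\le1/2$. Fix any such $X$. The group $\{e^{\tau X}\}$ is not relatively compact, so it is not contained in a stabilizer. Therefore
\begin{equation}\label{eq:X}
X^T\xi\ne0\qquad\mbox{for all }\xi\in\cO~.
\end{equation}
Let $Zf=\frac{d}{d\tau}\pi(e^{\tau X})f|_{\tau=0}$. The operator $Z$ maps $\cE$ into itself. By Lemma \ref{lem:basic}(c), the curve $\tau\mapsto\pi(e^{\tau X})f$ is smooth in $\cS_H$ for each $f\in\cE$.

The third lemma brings a localized system into a normal form. Its last step is a version of Higman's linearization trick \cite{Hi}.

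\begin{lemma}\label{lem:normal}
Suppose that an $(N+3N_0)$-localized system of some kind exists. Let $0\ne\psi\in\cE$, and let $k\ge2$ be even. For sparse $\Lambda_H$, all sufficiently large $L$, and every $\nu\in\N$, there is an $N$-localized system of the same kind of the form
\begin{equation}\label{eq:normal}
\big(\pi(\gamma)Z^l\psi\big)_{\gamma\in\Gamma_0,\ 0\le l<k}~\cup~\bigcup_{i=1}^n\big(\pi(\gamma)w_i\big)_{\gamma\in\Gamma_i}~,\qquad w_i=\partial_{Xx_i}^k\theta_i~.
\end{equation}
Here $x_i\in\R^d$, $\theta_i\in\cE$ and $\Gamma_i\subset\Gamma_0$, and each $\gamma\in\Gamma_0$ lies in exactly $(d+1)\nu$ of the sets $\Gamma_i$. The conditions on $\Lambda_H$ and $L$ do not depend on $\nu$.
\end{lemma}

\begin{proof}
The functions $Z^l\psi$ are linearly independent. Otherwise they would span a finite-dimensional $Z$-invariant subspace of $\cE$, which contains an eigenvector $f$. Each $\pi(e^{\tau X})f$ would be a multiple of $f$. The spectrum of $f$, a compact subset of $\cO$, would then be invariant under $\{e^{\tau X^T}\}$, contradicting properness.

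Fix a closed ball $K\subset\cO$. Choose $u_1,\ldots,u_d\in\cE$ with spectra in $K$, such that the $u_j$ and the $Z^l\psi$ with $l<k$ are jointly independent. Apply Lemma \ref{lem:absorb} to these $k+d$ functions, with order $N+3N_0$. If $S$ is the synthesis operator of the given system $(f_i)_{i\in I}$, then $J(1\oplus S)$ is the synthesis operator of a system of the same kind and order. This system consists of the functions $\pi(\gamma)Z^l\psi$, $\pi(\gamma)u_j$ and $J(0,f_i)$.

By Lemma \ref{lem:match}, we can reindex both the functions $J(0,f_i)$ and the $d$-tuples $(\pi(\gamma)u_j)_j$ by $\Gamma_0\times\{1,\ldots,\nu\}$, with bounded displacement. Apart from the $\pi(\gamma)Z^l\psi$, the system then consists of one block
\[
\pi(\gamma)\big(\pi(g)u_1,\ldots,\pi(g)u_d,\ b\big)
\]
for each index $(\gamma,s)$. Here $g=g_{\gamma,s}$ stays in a compact set. By (\ref{eq:synth}), $b=b_{\gamma,s}$ stays in a bounded subset of $\cS_{N+3N_0}$. By Lemma \ref{lem:basic}(b),(d) and Lemma \ref{lem:stab}, we may assume that only finitely many pairs $(g,b)$ occur, and that $b\in\cE$. The system remains $N$-localized.

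Fix one of these pairs, and put $u_j'=\pi(g)u_j$. These functions have spectra in a compact convex set $K'\subset\cO$, a linear image of $K$. By (\ref{eq:X}), the compact convex set $X^TK'$ does not contain $0$. So the set of $x$ with $\langle Xx,\xi\rangle>0$ for all $\xi\in K'$ is open and nonempty. Choose a basis $x_1',\ldots,x_d'$ of $\R^d$ in this set, and put $v_j=Xx_j'$. Every element of $\cE$ with spectrum in $K'$ then belongs to each of the spaces $\partial_{v_j}^k\cE$. Moreover, $\sum_j\langle v_j,\xi\rangle^k>0$ on $\cO$, by (\ref{eq:X}) and because $k$ is even. Hence
\[
b=\sum_{j=1}^db_j~,\qquad\mbox{where}\quad\widehat{b_j}(\xi)=\frac{\langle v_j,\xi\rangle^k}{\sum_{j'}\langle v_{j'},\xi\rangle^k}\,\widehat b(\xi)~,\quad b_j\in\partial_{v_j}^k\cE~.
\]

In all blocks, replace $u_j'$ by $u_j'+tb_j\in\partial_{v_j}^k\cE$. By Lemma \ref{lem:stab}, this preserves the kind if $t>0$ is small. Then replace $b$ by
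\[
\sum_j(u_j'+tb_j)-tb=\sum_ju_j'\in\partial_{v_1}^k\cE~.
\]
This is an invertible block diagonal change of the synthesis operator. All $d+1$ members of each block now have the required form. We obtain (\ref{eq:normal}) by letting $i$ enumerate the finitely many combinations of a slot $s$, a pair $(g,b)$ and a position within the block.
\end{proof}

The perturbations that we are going to use are small, but they are located far from the origin. To measure them, we define on $\cE$ the seminorm
\[
[f]=\inf\Big\{\sum_m|f_m|_{N+N_0}~:~f=\sum_mT_{z_m}f_m\ \mbox{ (finite sum)},\ z_m\in\R^d,\ f_m\in\cE\Big\}~.
\]
It is translation invariant, and $[f]\le|f|_{N+N_0}$.

\begin{lemma}\label{lem:far}
Let $\bigcup_{j=1}^p(\pi(\gamma)f^{(j)})_{\gamma\in\Gamma^{(j)}}$ be an $N$-localized system, with $f^{(j)}\in\cE$ and $\Gamma^{(j)}\subset\Gamma_0$. There is $\kappa'>0$ such that the kind is preserved when the $f^{(j)}$ are replaced by any $\tilde f^{(j)}\in\cE$ with $[\tilde f^{(j)}-f^{(j)}]<\kappa'$.
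\end{lemma}

\begin{proof}
Write each difference as a finite sum $\sum_mT_{z_m}f_m$ with $\sum_m|f_m|_{N+N_0}<\kappa'$. Choose $r\ge1$ larger than all the $|z_m|$ that occur. By (\ref{eq:rho}),
\[
\rho_r(\gamma^{-1}g)\le2\rho\big((\gamma T_{z_m})^{-1}g\big)~.
\]
Consider the synthesis operator of $(\pi(\gamma T_{z_m})f_m)_{\gamma\in\Gamma^{(j)}}$, with the indices located at $\gamma$. By (\ref{eq:synth}) and (\ref{eq:grid}), its norm $\|\cdot\|_{N,r}$ is at most $C|f_m|_{N+N_0}$, with $C$ independent of $z_m$ and $r$. So the synthesis operator of the system changes by at most $Cp\kappa'$ in $\|\cdot\|_{N,r}$, and Lemma \ref{lem:stab} applies.
\end{proof}

The last lemma replaces all generators in (\ref{eq:normal}) by a single one.

\begin{lemma}\label{lem:single}
Let (\ref{eq:normal}) be an $N$-localized system, let $M<k$ be a positive integer, and let $\delta_0>0$. There are $\psi'\in\cE$ with $|\psi'-\psi|_M<\delta_0$, vectors $y_i\in L\Z^d$, and numbers $0<k\tau_0<\tau_n<\cdots<\tau_1\le1$ such that, for
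\begin{equation}\label{eq:Gamma}
\Gamma=\bigcup_{l=0}^{k-1}\Gamma_0\,e^{l\tau_0X}~\cup~\bigcup_{i=1}^n\Gamma_i\,T_{-y_i}e^{\tau_iX}~,
\end{equation}
the family $\pi(\Gamma)\psi'$ is an $N$-localized system of the same kind.
\end{lemma}

\begin{proof}
For $0<\tau\le1$, consider the normalized Taylor remainder
\[
P_\tau=\frac{k!}{\tau^k}\Big(\pi(e^{\tau X})-\sum_{l<k}\frac{\tau^l}{l!}Z^l\Big)=k\int_0^1(1-s)^{k-1}\pi(e^{s\tau X})Z^k\,ds~.
\]
For each fixed $f\in\cE$, the second expression shows that
\begin{equation}\label{eq:taylor}
\sup_{0<\tau\le1}[P_\tau f]<\infty~,\qquad\lim_{\tau\to0}[P_\tau f-Z^kf]=0~.
\end{equation}

{\em Step 1: The perturbations.} Given $r_i\ge1$, choose $y_i\in L\Z^d$ with $|y_i-r_ix_i|\le L\sqrt d$, and put
\[
t_i=r_i^{1/2-k}\,T_{y_i}\theta_i~.
\]
Differentiating the relation $\pi(e^{\tau X})T_y=T_{e^{\tau X}y}\,\pi(e^{\tau X})$ gives $ZT_y=T_y(Z-\partial_{Xy})$. Therefore
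\[
Z^lt_i=r_i^{1/2-k+l}\,T_{y_i}\big(r_i^{-1}Z-\partial_{Xy_i/r_i}\big)^l\theta_i~.
\]
As $r_i\to\infty$, the function to which $T_{y_i}$ is applied converges to $(-\partial_{Xx_i})^l\theta_i$ in $\cS_H$. Since $k$ is even and $[\,\cdot\,]$ is translation invariant, we obtain
\begin{equation}\label{eq:tag1}
[Z^lt_i]\to0\quad(l<k)~,\qquad[r_i^{-1/2}Z^kt_i-T_{y_i}w_i]\to0~.
\end{equation}
For fixed $\tau$, we also have $[\pi(e^{\tau X})t_i]\le r_i^{1/2-k}|\pi(e^{\tau X})\theta_i|_{N+N_0}\to0$. Together with (\ref{eq:tag1}) and the first expression for $P_\tau$, this gives the first of the following two limits. The second follows from Lemma \ref{lem:basic}(b) and $M<k$:
\begin{equation}\label{eq:tag2}
[P_\tau t_i]\to0\quad(\tau\mbox{ fixed})~,\qquad|t_i|_M\le Cr_i^{M+1/2-k}\to0~.
\end{equation}

{\em Step 2: Choice of the parameters.} Let $\kappa'$ be the constant of Lemma \ref{lem:far} for the system (\ref{eq:normal}). Fix $\delta>0$ with $(n+2)\delta<\min(\kappa',\delta_0)$. We choose $r_1,\tau_1,r_2,\tau_2,\ldots$ in this order. Suppose that the choices for the indices $j<i$ have been made, and put $\psi_{i-1}=\psi+\sum_{j<i}t_j$. By (\ref{eq:taylor})--(\ref{eq:tag2}), we can take $r_i$ so large that each of the quantities
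\begin{gather*}
|t_i|_M~,\qquad[Z^lt_i]\quad(l<k)~,\qquad[P_{\tau_j}t_i]\quad(j<i)~,\\
[r_i^{-1/2}Z^kt_i-T_{y_i}w_i]~,\qquad r_i^{-1/2}\sup_{0<\tau\le1}[P_\tau\psi_{i-1}]
\end{gather*}
is less than $\delta$. Then take $\tau_i\in(0,1]$, smaller than its predecessors, with $[P_{\tau_i}t_i-Z^kt_i]<\delta$.

Put $\psi'=\psi+\sum_{i=1}^nt_i$. Then $|\psi'-\psi|_M<\delta_0$, and $[Z^l\psi'-Z^l\psi]<\kappa'$ for $l<k$. Furthermore,
\begin{align*}
r_i^{-1/2}P_{\tau_i}\psi'-T_{y_i}w_i={}&r_i^{-1/2}P_{\tau_i}\psi_{i-1}+r_i^{-1/2}(P_{\tau_i}-Z^k)t_i\\
&+\big(r_i^{-1/2}Z^kt_i-T_{y_i}w_i\big)+\sum_{j>i}r_i^{-1/2}P_{\tau_i}t_j~,
\end{align*}
and each summand has seminorm less than $\delta$. Hence $w_i'=r_i^{-1/2}T_{-y_i}P_{\tau_i}\psi'$ satisfies $[w_i'-w_i]<\kappa'$. By Lemma \ref{lem:far}, we may replace $\psi$ by $\psi'$ and $w_i$ by $w_i'$ in (\ref{eq:normal}).

{\em Step 3: From differences to samples.} For $\gamma\in\Gamma_i$, the function $\pi(\gamma)w_i'$ is a nonzero multiple of $\pi(\gamma T_{-y_i}e^{\tau_iX})\psi'$, plus a linear combination of the functions $\pi(\gamma T_{-y_i})Z^l\psi'$ with $l<k$. The latter belong to the system, because $\gamma T_{-y_i}\in\Gamma_0$. The coefficients depend only on $i$ and $l$. So replacing $\pi(\gamma)w_i'$ by $\pi(\gamma T_{-y_i}e^{\tau_iX})\psi'$ amounts to composing the synthesis operator with a triangular $2\times2$ block matrix. This matrix and its inverse have bounded entries, which vanish unless the two locations are a bounded distance apart. It is therefore an $N$-local isomorphism.

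Finally, $\tau_0^{-l}(\pi(e^{\tau_0X})-1)^l\psi'\to Z^l\psi'$ in $\cS_H$ as $\tau_0\to0$. By Lemma \ref{lem:stab}, for small $\tau_0<\tau_n/k$ we may replace the functions $Z^l\psi'$ by these differences. An invertible block diagonal change replaces the differences by the functions $\pi(e^{l\tau_0X})\psi'$, $0\le l<k$. The resulting family is $\pi(\Gamma)\psi'$, and moving its locations to the points of $\Gamma$ is a bounded displacement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:stab}, the set of $\psi$ that admit a set $\Gamma$ as in (a) is open with respect to $|\cdot|_{N+N_0}$. The same holds for $\Gamma'$. We show that both sets are dense in $\cS_H$.

By Lemma \ref{lem:basic}(d), it suffices to approximate a given $0\ne\psi\in\cE$ in a given norm $|\cdot|_M$. Choose an even $k>M$. An $(N+3N_0)$-localized system of the given kind exists: for frames by Remark \ref{rem:frame}, for Riesz sequences by Lemma \ref{lem:absorb}, and for bases by assumption. Fix a sparse $\Lambda_H$. For all large $L$ and all $\nu$, Lemmas \ref{lem:normal} and \ref{lem:single} provide $\psi'$ as close to $\psi$ as we like, and a set $\Gamma$ of the form (\ref{eq:Gamma}). It remains to examine this set.

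The set $\Gamma$ contains $\Gamma_0$. It is contained in $\bigcup_\tau\Gamma_0e^{\tau X}$, where $\tau$ runs through finitely many values in $[0,1]$, and the sets listed in (\ref{eq:Gamma}) correspond to distinct values. The matrices $e^{\tau X}$ are distinct for distinct $\tau$. Hence, for sparse $\Lambda_H$, these sets are disjoint and $\Gamma$ is a separated net.

Each node $(hz,h)$ of $\Gamma_0$ contributes exactly $m=k+(d+1)\nu$ points to $\Gamma$. They have the form $(h(z-y),he^{\tau X})$, with $y\in\{0,y_1,\ldots,y_n\}$ and $\tau\in[0,1]$. Such a point lies in $(x_0,h_0)B(C,R)$ if and only if
\[
he^{\tau X}\in h_0C\qquad\mbox{and}\qquad|e^{-\tau X}(z-y-h^{-1}x_0)|\le R~.
\]
Since $\|e^{\pm\tau X}\|\le2$, for large $R$ the second condition follows from $|z-h^{-1}x_0|\le R/3$, and it implies $|z-h^{-1}x_0|\le3R$. Fix $C$ so large that every translate $h_0C$ contains the arc $\{he^{\tau X}:0\le\tau\le1\}$ for some $h\in\Lambda_H$. The number of such arcs that meet $h_0C$ is bounded uniformly in $h_0$. Since $\mu(B(C,R))$ is a constant multiple of $R^d$, we conclude that
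\begin{equation}\label{eq:dens}
D^-(\Gamma)\ge c_1mL^{-d}~,\qquad D^+(\Gamma)\le c_2mL^{-d}~,
\end{equation}
with $c_1,c_2>0$ independent of $L$ and $\nu$. Taking $\nu=1$ and $L$ large gives $D^+(\Gamma)<\varepsilon$. Fixing $L$ and taking $\nu$ large gives $D^-(\Gamma)>1/\varepsilon$. So both open sets are dense, and (a) holds on their intersection.

For (b), let $\psi$ and $\Gamma$ be as in (a), and let $U$ be a small symmetric neighborhood of the identity. A $U$-dense set contains a point $\gamma u_\gamma$ with $u_\gamma\in U$, for each $\gamma\in\Gamma$. For small $U$, these points form a separated net. By Lemma \ref{lem:basic}(b), $|\pi(u_\gamma)\psi-\psi|_{N+N_0}$ is uniformly small, so Lemma \ref{lem:stab} applies.

Finally, let $0\ne\theta\in C_c^\infty(\R^d)\cap\cS_{N+3N_0}$. By Lemma \ref{lem:basic}(d), a function satisfying (a) can be approximated in $|\cdot|_{N+N_0}$ by elements of ${\rm span}\,\pi(G)\theta\subset C_c^\infty(\R^d)$. Close approximants satisfy (a) with the same sets $\Gamma$ and $\Gamma'$. They lie in $\cS_{N+N_0+1}$, which is all that the proof of (b) requires.
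\end{proof}

\section{Verifying the existence of localized bases}\label{sec:ex}

To apply Theorem \ref{thm:main} to bases, we have to exhibit a single localized basis of high order. For compactly supported generators we also need a function $\theta\in C_c^\infty(\R^d)\cap\cS_{N+3N_0}$. For similitude, diagonal and shearlet groups, such functions are obtained by imposing enough vanishing moments; this follows from the decay estimates in \cite[Lemma 3.7 and Section 4]{Fu}. Further groups are treated in \cite{FR}.

\subsection{Similitude groups}\label{sub:sim}

Let $H=\R^+\cdot SO(d)$ for $d\ge2$, and $H=\R\setminus\{0\}$ for $d=1$. Then $\cO=\R^d\setminus\{0\}$.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
We have $\cS_H=\cS_0(\R^d)$, with the same topology. Indeed, the estimate of $|f|_N$ by Schwartz seminorms follows by integration by parts, because $\widehat f$ and its derivatives decay rapidly at $0$ and at $\infty$. The converse follows from the inversion formula, because the Schwartz seminorms of $\pi(g)\varphi$ grow at most like powers of $\rho(g)$.

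The $2^d-1$ generators of the tensor product Meyer basis \cite{Me} lie in $\cE$, and the dyadic grid is a net in $G$. This orthonormal basis is therefore $N$-localized for every $N$, and Theorem \ref{thm:main} applies.

In its proof we can take $X=\frac12{\rm id}$ and $\Lambda_H=\{a^j{\rm id}:j\in\Z\}$ with $a$ large. Then (\ref{eq:Gamma}) involves only positive scalar dilations, and the proof of part (b) applies to sets that are dense enough in $\R^d\rtimes\R^+$.

The spaces $\dot B^s_{p,q}$ are coorbit spaces for this group. For $|s|\le s_0$ and $1\le p,q<\infty$, their control weights are bounded by a common power of $\rho$ \cite[Theorem 4.4 and Remark 4.5]{Fu}. Choose $N$ according to Remark \ref{rem:coorbit}.
\end{proof}

For this choice of $\Lambda_H$, the count leading to (\ref{eq:dens}) also works when the range of scales grows together with $R$. So for $d=1$, part (b) of Theorem \ref{thm:intro} also holds for the affine Beurling densities of \cite{HK1}.

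\begin{remark}\label{rem:seip}\rm
Let $d=1$, and consider the Cauchy wavelet with $\widehat\psi(\xi)=\xi^\alpha e^{-\xi}$ for $\xi>0$ and $\widehat\psi(\xi)=0$ otherwise. For large $\alpha$, it satisfies any prescribed finite set of smoothness, decay and moment conditions. If $\pi(\Gamma)\psi$ were a Riesz basis of $\Lt$, its elements with positive dilation parameter would form a Riesz basis of the Hardy space. Their locations would then be both sampling and interpolating for a weighted Bergman space, which is impossible by \cite{Se}. Thus no criterion of the type given in \cite{Fu} can ensure that a wavelet admits critical sampling.
\end{remark}

\subsection{Diagonal groups and products}

For the diagonal group, tensor products of the one-dimensional Meyer basis form an $N$-localized basis for every $N$. More generally, it suffices that one factor of a product has a basis.

\begin{proposition}\label{prop:prod}
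Let $H_j<{\rm GL}(d_j,\R)$, $j=1,2$, be irreducibly admissible, and let $H=H_1\times H_2$ act block diagonally. If $H_1$ has an $N$-localized basis, then so does $H$.
\end{proposition}

\begin{proof}
The group $H$ is irreducibly admissible, with orbit $\cO_1\times\cO_2$. We have $G=G_1\times G_2$ and $\rho(g_1,g_2)\le2\rho(g_1)\rho(g_2)$. Taking $\varphi=\varphi_1\otimes\varphi_2$, we see that tensor products of $N$-local operators are $N$-local.

The basis for $H_1$ and Lemma \ref{lem:match} give an $N$-local isomorphism $\Lt(\R^{d_1})\oplus\Lt(\R^{d_1})\to\Lt(\R^{d_1})$. Tensoring with the identity yields an $N$-local isomorphism $\Phi:\Lt\oplus\Lt\to\Lt$, where $d=d_1+d_2$.

Let $S:\ell^2(I)\to\Lt$ be the synthesis operator of the Parseval frame in Remark \ref{rem:frame}. Then
\[
(c,f)\mapsto(1-S^*S)c+S^*\Phi(Sc,f)
\]
is an $N$-local isomorphism $\ell^2(I)\oplus\Lt\to\ell^2(I)$. Its inverse is $c\mapsto((1-S^*S)c+S^*f_1,f_2)$, where $(f_1,f_2)=\Phi^{-1}Sc$. On the other hand, Lemmas \ref{lem:match} and \ref{lem:absorb} give an $N$-local isomorphism $\ell^2(I)\oplus\Lt\to\Lt$. Combining the two, we obtain an $N$-local isomorphism $\ell^2(I)\to\Lt$. It is the synthesis operator of the desired basis.
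\end{proof}

\subsection{Shearlet groups}

For the shearlet groups themselves, the hypothesis on bases is not decided here. The parts of Theorem \ref{thm:main} that concern frames and Riesz sequences apply without restriction. Thus a generic shearlet generates frames on sets of arbitrarily small density, and Riesz sequences on sets of arbitrarily large density, in both cases with dual molecules of any prescribed order.

Bases are available after adding one variable. Let $H$ be the product of a two-dimensional shearlet group with the group $\R\setminus\{0\}$ of dilations in a third variable. By Proposition \ref{prop:prod} and Theorem \ref{thm:main}, every sufficiently fine sampling of a generic wavelet in $\cS_H$ contains a Riesz basis of $\Lt(\R^3)$. Taking for $\theta$ a tensor product, we also obtain such bases with a single generator in $C_c^\infty(\R^3)$. By Remark \ref{rem:coorbit}, they can be chosen to be unconditional bases of all spaces $Co({\rm L}^{p,q}_v(G))$, $1\le p,q<\infty$, whose control weights are bounded by a prescribed power of $\rho$.

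\end{document}
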